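# The central limit theorem for barycenters in arbitrary CAT(κ) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $n^{-1/2}$-fluctuations of the empirical barycenter of every finite-variance distribution on every separable Hadamard space. We do the same for every distribution on a CAT(1) ball of radius less than $\pi/2$. No smoothness, stratification, finite dimension or local compactness is assumed. Up to an error $o(n^{-1/2})$, the empirical barycenter is a fixed Lipschitz function of an ordinary sample mean in a Hilbert space. From this we deduce a necessary and sufficient condition for a limit law to exist. For almost every distribution the limit exists, is Gaussian, and is recovered by the bootstrap. On CAT(0) polyhedral complexes the limit exists for every distribution. In general it can fail to exist.

## 1. Setting and results

Throughout, $(M,d)$ is complete and separable, and one of the following holds.

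- **(A)** $M$ is CAT(0), and all measures considered have a finite second moment.
- **(B)** $M$ is a closed ball $B(o,r)$, $r<\pi/2$, in a complete CAT(1) space.

After scaling, this covers every upper curvature bound. At radius $\pi/2$, barycenters can already be non-unique.

For a probability measure $\nu$, the function $F_\nu(x)=\frac12\int d^2(x,y)\,d\nu(y)$ has a unique minimizer $b(\nu)$, the *barycenter* [St, Y]. Fix $\mu$, and let $X,X_1,X_2,\dots$ be i.i.d. with law $\mu$. Write
$$b=b(\mu),\qquad \sigma^2=\mathbb E\,d^2(b,X),\qquad \mu_n=\tfrac1n\textstyle\sum_{i\le n}\delta_{X_i},\qquad b_n=b(\mu_n).$$
Let $T$ be the completed tangent cone at $b$, which is a separable CAT(0) space. Let $\log:M\to T$ be the logarithm at $b$, and put $\langle v,w\rangle=|v||w|\cos\angle(v,w)$.

### Previous results

The *size* of $d(b_n,b)$ is understood in this generality. Building on Sturm [St], Le Gouic–Paris–Rigollet–Stromme [LPRS] and Escande [E], Brunel and Serres [BS] proved dimension-free $n^{-1/2}$ bounds in case (A), and in case (B) for $r<\pi/4$. Schötz [Sc] and Boukhateb–Brunel–Stromme [BBS] reached $r<\pi/2$ and sharpened the constants.

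The *distribution* of the error was known only under additional structure. There are central limit theorems on manifolds [BP], open books [H+], planar cones [HMMN], and tree and orthant spaces [BLO, BL]. To my knowledge, the most general is that of Mattingly, Miller and Tran [MMT]. It treats smoothly stratified CAT(κ) spaces, which are built from finite-dimensional manifolds, and measures that are "localized", "amenable" and "immured". Amenability is a dominated second-order differentiability assumption. They express the limit through the directional derivative of the barycenter map.

### New results

**Theorem 1 (linearization).** *For every $\mu$ there exist*

- *a separable Hilbert space $H$,*
- *a Lipschitz map $\Phi:\operatorname{supp}\mu\to H$ with $\mathbb E\Phi(X)=0$ and $|\Phi(y)|\le d(b,y)$,*
- *a Lipschitz map $\Psi:H\to M$ with $\Psi(0)=b$,*

*such that*
$$n\,\mathbb E\,d^2\Big(b_n,\ \Psi\Big(\frac1n\sum_{i=1}^n\Phi(X_i)\Big)\Big)\longrightarrow0 .$$
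*In case (A), both maps are $1$-Lipschitz. If $G$ is the centered Gaussian vector with the covariance of $\Phi(X)$, then*
$$\sqrt n\;W_2\big(\operatorname{law}b_n,\ \operatorname{law}\Psi(G/\sqrt n)\big)\longrightarrow0 .$$

One consequence is that the textbook radius $1.96\,\hat\sigma_n/\sqrt n$ gives a valid 95% confidence ball in every Hadamard space.

**Corollary.** *In case (A), let $\hat\sigma_n^2=\frac1n\sum_i d^2(b_n,X_i)$. For every $\mu$ and every $u\ge1.25$,*
$$\liminf_{n}\ \mathbb P\big(d(b_n,b)\le u\hat\sigma_n/\sqrt n\big)\ \ge\ \mathbb P(|N(0,1)|\le u).$$

Let $\mathcal B=\{g\in L^\infty(\mu):\int g\,d\mu=0\}$. For $g\in\mathcal B$ with $g\geq-1$, put $\beta(g)=b((1+g)\mu)$. Call $\mu$ **differentiable** if
$$Dg=\lim_{t\downarrow0}t^{-1}\log\beta(tg)$$
exists in $T$ for every $g\in\mathcal B$.

**Theorem 2 (exact criterion).** *The following are equivalent.*

1. *$\sqrt n\log b_n$ converges in law in $T$.*
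2. *$\mu$ is differentiable.*
3. *$\psi(z)=\lim_{t\downarrow0}t^{-1}\log\Psi(tz)$ exists for every $z\in H$.*

*The limit law is then the law of $\psi(G)$.*

Call $\mu$ **regular** if it is differentiable and there is a seminorm $s$ on $\mathcal B$ such that
$$\lim_{t\downarrow0}t^{-1}d(\beta(tg),\beta(tg'))=d(Dg,Dg')=s(g-g')\qquad(g,g'\in\mathcal B).\tag{R}$$

To define "almost every", fix increasing finite Borel partitions $\mathcal P_k$ that generate the Borel σ-algebra of $M$. Call a random probability measure $\mu$ **spread out** if the following holds for each $k$. After discarding the cells that are a.s. null, the weights $(\mu(A))_{A\in\mathcal P_k}$ are a.s. positive, and their conditional law given $(\mu(\cdot|A))_{A\in\mathcal P_k}$ is absolutely continuous on the simplex.

Dirichlet processes are spread out. So is, for any $\mu_0$ and $\varepsilon>0$, the small random reweighting
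$$d\mu\ \propto\ \exp\Big(\varepsilon\sum_k2^{-k}\sum_{A\in\mathcal P_k}U_{k,A}1_A\Big)d\mu_0,\qquad U_{k,A}\text{ i.i.d. uniform on }[-1,1].$$
To see the latter, condition on all the $U$'s of levels other than $k$.

**Theorem 3 (the classical theory holds generically).** *A spread-out random measure is almost surely regular. For every regular $\mu$ the following hold.*

*(a) The cone $T$ contains an isometric copy $\mathcal H$ of a Hilbert space, with origin at the apex, and there is a Lipschitz map $I:\operatorname{supp}\mu\to\mathcal H$ with $\mathbb EI(X)=0$ and*
$$d\Big(\sqrt n\log b_n,\ n^{-1/2}\textstyle\sum_i I(X_i)\Big)\to0\quad\text{in probability.}$$
*Hence $\sqrt n\log b_n$ converges in law to a centered Gaussian vector $Z\in\mathcal H$, possibly zero.*

*(b) Let $b_n^*$ be the barycenter of a bootstrap resample. The conditional law of $\sqrt n\,d(b_n^*,b_n)$ converges in probability to the law of $|Z|$. If $Z\ne0$, bootstrap confidence balls therefore have asymptotically exact coverage.*

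*(c) Split the sample into a fixed number $P$ of equal batches. The barycenter of the $P$ batch barycenters is within $o_{\mathbb P}(n^{-1/2})$ of $b_n$.*

Brunel and Serres asked whether aggregating barycenters computed in parallel helps when the distribution has no symmetry. Part (c) shows that, for almost every distribution, it is asymptotically as good as using the full sample.

**Theorem 4 (polyhedral complexes).** *Let $M$ be a locally finite CAT(0) Euclidean polyhedral complex with finitely many isometry types of cells, for example a space of phylogenetic trees. Let $\mu$ be any measure with finite second moment. Put $E=\{v\in T:\mathbb E\langle v,\log X\rangle=0\}$. Then*
$$Q(v)=\lim_{t\downarrow0}t^{-2}\big(F_\mu(\exp tv)-F_\mu(b)\big)$$
*exists for all $v\in E$, and*
$$\sqrt n\log b_n\ \Longrightarrow\ \operatorname*{argmin}_{v\in E}\{Q(v)-\mathbf G(v)\}.$$
*Here $\mathbf G$ is a continuous centered Gaussian field on $E$ with covariance $\mathbb E[\langle v,\log X\rangle\langle v',\log X\rangle]$.*

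**Theorem 5 (a limit need not exist).** *There is a $C^{1,1}$ Riemannian metric on $\mathbb R^2$ that is CAT(0), and a measure with four atoms, for which $\sqrt n\,d(b_n,b)$ does not converge in law.*

So Theorem 1 cannot be improved to convergence in law, and "almost surely" cannot be removed from Theorem 3. All these results are asymptotic, and no rate for the remainders is claimed.

**Method.** Conditioning on a finite partition reduces $b_n$ to a finite-dimensional perturbation of $\mu$. This replaces entropy bounds. The directions in which the barycenter can move form a convex set, on which the first variations of the squared distances are affine. Affine functions on a CAT(0) space carry a Hilbert structure, and this replaces Taylor expansion.

## 2. Preliminaries

We use standard CAT(κ) geometry from [BH]. Put $K=c=1$ in case (A). In case (B), put $K=2r/\sin 2r$ and $c=4\pi^{-2}\cos r$. Let $L=K/c$.

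By angle comparison, the logarithm at any point is $K$-Lipschitz, and $(1+o(1))$-Lipschitz on small balls around that point. In a tangent cone,
$$\langle v,w\rangle=\lim_{s\to\infty}|w|\big(s|w|-d(v,sw)\big),$$
so $\langle\cdot,w\rangle$ is concave and $|w|$-Lipschitz. Set
$$f_x(y)=\tfrac12\big(d^2(b,y)-d^2(x,y)\big).$$
We need four known facts:
$$|d^2(x,y)-d^2(x',y)-d^2(x,y')+d^2(x',y')|\le2K\,d(x,x')\,d(y,y'),\tag{Q}$$
$$\textstyle\int\langle v,\log y\rangle\,d\mu(y)\le0\qquad(v\in T),\tag{O}$$
$$f_x(y)\le\langle\log x,\log y\rangle+C\,d^2(x,b),\tag{C}$$
$$F_\nu(x)-F_\nu(b(\nu))\ge\tfrac c2\,d^2(x,b(\nu)).\tag{V}$$

Integrating the first variation formula along $[x,x']$ gives (Q). First variation at the minimizer $b$ gives (O). In case (A), (C) is the cosine comparison and (V) is [St, Proposition 4.4].

In case (B), quadratic variance inequalities are due to [Sc, BBS]. Here is a short proof of (C) and (V). Let $t=d(b,x)$, $\theta=d(b,y)$ and $\alpha=\angle_b(x,y)$. Comparison gives
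$$\cos d(x,y)\le\cos t\cos\theta+\sin t\sin\theta\cos\alpha.\tag{1}$$
If the perimeter is at least $2\pi$, this holds because $\cos d(x,y)\le\cos(t+\theta)$. Since $\arccos^2$ is convex,
$$-f_x(y)\ge\frac{\theta}{\sin\theta}\big(\cos\theta-\cos d(x,y)\big)\ge(1-\cos t)\,\theta\cot\theta-\theta\sin t\cos\alpha.\tag{2}$$
This proves (C). Now take $x=o$ in (1), multiply by $\theta/\sin\theta\ge1$, integrate, and use (O). The result is $\int\theta\cot\theta\,d\mu\ge\cos r$. Integrating (2) then gives $F_\mu(x)-F_\mu(b)\ge(1-\cos t)\cos r$. As $\mu$ is arbitrary, (V) follows.

In a CAT(0) space, (Q) implies the *quadrilateral inequality*: the sum of the squared diagonals of a quadrilateral is at most the sum of its squared sides.

The next lemma is the leave-one-out bound of [E, BS], in the weighted form of [Sc].

**Lemma 6.** *(a) $d(b(\nu),b(\nu'))\le L\,W_1(\nu,\nu')$. In particular,*
$$d(\beta(g),\beta(g'))\le L\sigma\|g-g'\|_{L^2(\mu)}.\tag{3}$$

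*(b) Let $Y_i\sim\nu_i$ be independent, with independent copies $Y_i'$. Let $w_1,\dots,w_n\ge0$ sum to one. Then*
$$\mathbb E\,d^2\Big(b\big(\textstyle\sum w_i\delta_{Y_i}\big),b\big(\sum w_i\nu_i\big)\Big)\le\frac{L^2}2\sum w_i^2\,\mathbb E\,d^2(Y_i,Y_i').$$

*Proof.* (a) Let $x=b(\nu)$ and $x'=b(\nu')$. Adding (V) for $\nu$ and $\nu'$ gives $c\,d^2(x,x')\le\int(f_x-f_{x'})\,d(\nu-\nu')$. By (Q), the integrand is $Kd(x,x')$-Lipschitz. For (3), use $W_1((1+g)\mu,(1+g')\mu)\le\int|g-g'|\,d(b,\cdot)\,d\mu$.

(b) Call the two barycenters $x$ and $\bar x$. Let $x^i$ be $x$ recomputed with $Y_i'$ in place of $Y_i$. Add (V) for the two measures, take expectations, and exchange $Y_i$ with $Y_i'$:
$$c\,\mathbb Ed^2(x,\bar x)\le\tfrac14\sum_iw_i\,\mathbb E\big[d^2(x,Y_i')-d^2(x,Y_i)+d^2(x^i,Y_i)-d^2(x^i,Y_i')\big].$$
Apply (Q) and the bound $d(x,x^i)\le Lw_i\,d(Y_i,Y_i')$ from (a). ∎

## 3. The Hilbert space

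Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Let $\hat T$ be the ultrapower of $T$, consisting of bounded sequences with distance $\lim_\omega d(v_m,v_m')$. It is a complete CAT(0) space containing $T$, and its geodesics are ultralimits of geodesics. For $v=(v_m)\in\hat T$, define
$$\ell_v(y)=\lim\nolimits_\omega\langle v_m,\log y\rangle.$$

This limit also holds in $L^1(\mu)$. Indeed, the functions involved are equi-Lipschitz and vanish at $b$. On such a family pointwise convergence is metrizable, because $M$ is separable, so dominated convergence applies.

The map $v\mapsto\ell_v(y)$ is concave, and $\int\ell_v\,d\mu\le0$ by (O). Define
$$\hat E=\Big\{v\in\hat T:\int\ell_v\,d\mu=0\Big\},\qquad E=\hat E\cap T.$$
These sets are closed and convex, and they contain $0$. The set $E$ is the escape cone of [MMT].

**Proposition 7.** *There are a separable Hilbert space $H$, a $K$-Lipschitz map $\Phi:\operatorname{supp}\mu\to H$, and a $1$-Lipschitz map $p:\hat E\to H$ that is affine along geodesics, such that*
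$$\ell_v(y)=\langle p(v),\Phi(y)\rangle\qquad(v\in\hat E,\ y\in\operatorname{supp}\mu).\tag{4}$$
*Moreover $|\Phi(y)|\le d(b,y)$, $\int\Phi\,d\mu=0$, and the values of $\Phi$ span a dense subspace.*

That affine functions on CAT spaces are Hilbertian was discovered by Lytchak and Schroeder [LyS]. We give a direct proof of the version we need.

*Proof.* Regard each $\ell_v$ as a function on $\operatorname{supp}\mu$. For a geodesic $(v_s)_{s\in[0,1]}$ in $\hat E$, the function $\ell_{v_s}-(1-s)\ell_{v_0}-s\ell_{v_1}$ is continuous, nonnegative, and has integral zero. So it vanishes, and $v\mapsto\ell_v$ is affine on $\hat E$. Put
$$U=\{\lambda(\ell_v-\ell_{v'}):\lambda>0,\ v,v'\in\hat E\},\qquad\|u\|=\inf\{\lambda\,d(v,v'):u=\lambda(\ell_v-\ell_{v'})\}.$$
The set $U$ is closed under scalar multiplication, and $\|\cdot\|$ is homogeneous.

By moving $v$ towards $v'$, we can increase $\lambda$ without changing $u$ or $\lambda d(v,v')$. So any two representations can be given a common $\lambda$:
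$$u=\lambda(\ell_v-\ell_{v'}),\qquad u'=\lambda(\ell_w-\ell_{w'}).$$
Let $m_1,m_2,m_3,m_4$ be the midpoints of $[v,w]$, $[v,w']$, $[v',w']$, $[v',w]$. Then
$$u+u'=2\lambda(\ell_{m_1}-\ell_{m_3}),\qquad u-u'=2\lambda(\ell_{m_2}-\ell_{m_4}).$$
Thus $U$ is a vector space.

The sides of the quadrilateral $m_1m_2m_3m_4$ are alternately at most $d(w,w')/2$ and $d(v,v')/2$. The triangle and quadrilateral inequalities in $\hat T$ therefore give
$$\|u+u'\|\le\|u\|+\|u'\|,\qquad\|u+u'\|^2+\|u-u'\|^2\le2\|u\|^2+2\|u'\|^2.$$
Applying the second inequality to $u+u'$ and $u-u'$ reverses it. So the parallelogram law holds.

The Lipschitz property of $\langle\cdot,w\rangle$, and (Q) in the CAT(0) space $T$, give
$$|u(y)|\le\|u\|\,d(b,y),\qquad|u(y)-u(y')|\le\|u\|\,d(\log y,\log y').$$
So $U$ is an inner product space. Evaluation at $y$ is represented by a vector $\Phi(y)$ in its completion, and $\Phi$ satisfies the stated bounds. Every $u\in U$ has mean zero, so $\int\Phi\,d\mu=0$.

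Let $H$ be the closed span of the $\Phi(y)$, and let $p(v)$ be the orthogonal projection of $\ell_v=\ell_v-\ell_0$ onto $H$. ∎

Define
$$Sg=\int g\,\Phi\,d\mu,\qquad\text{so that}\quad|Sg|\le\sigma\|g\|_{L^2(\mu)}.$$
If $\langle z,\Phi(X)\rangle$ is a.s. constant, then $z=0$. Hence $S(\mathcal B)$ is dense in $H$, and $G$ has full support.

The next lemma shows that, to first order, $\beta(g)$ depends on $g$ only through $Sg$.

**Lemma 8.** *Let $t_m\to0$ be positive. For $1\le i\le N$, let $g_m^i\to g^i$ in $(\mathcal B,\|\cdot\|_\infty)$. Put*
$$x_m^i=\beta(t_mg_m^i),\qquad v^i=(t_m^{-1}\log x_m^i)_m\in\hat T,\qquad\delta_{ij}=\lim\nolimits_\omega t_m^{-1}d(x_m^i,x_m^j).$$
*Then $v^i\in\hat E$, and for every permutation $\tau$,*
$$\sum_i\big\langle Sg^i,\ p(v^i)-p(v^{\tau(i)})\big\rangle\ge\frac c2\sum_i\delta_{i\tau(i)}^2.\tag{5}$$
*In particular, $\delta_{ij}\le L|Sg^i-Sg^j|$.*

*Proof.* Drop the index $i$ at first. By (3), $d(x_m,b)=O(t_m)$, so $\|f_{x_m}\|_{L^1(\mu)}=O(t_m)$. Comparing the minimizer $x_m$ with $b$ gives $\int f_{x_m}(1+t_mg_m)\,d\mu\ge0$. Hence $\int f_{x_m}d\mu\ge-O(t_m^2)$.

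By (C) and (O), the function
$$\langle\log x_m,\log\cdot\rangle+C\,d^2(x_m,b)-f_{x_m}$$
is nonnegative and has integral $O(t_m^2)$. Dividing by $t_m$, we obtain
$$\lim\nolimits_\omega t_m^{-1}f_{x_m}=\ell_v\quad\text{in }L^1(\mu).\tag{6}$$
It follows that $\int\ell_v\,d\mu\ge0$, so $v\in\hat E$.

Next, (V) gives
$$\int\big(f_{x_m^i}-f_{x_m^{\tau(i)}}\big)(1+t_mg_m^i)\,d\mu\ge\frac c2\,d^2(x_m^i,x_m^{\tau(i)}).$$
On summing over $i$, the terms without $g^i_m$ cancel. Divide by $t_m^2$ and use (6) and (4) to get (5).

For a transposition, (5) reads $c\,\delta_{ij}^2\le\langle Sg^i-Sg^j,p(v^i)-p(v^j)\rangle$. Since $|p(v^i)-p(v^j)|\le d(v^i,v^j)\le K\delta_{ij}$, the last claim follows. ∎

## 4. Proof of Theorem 1

Let $V_k\subset\mathcal B$ be the finite-dimensional space of $\mathcal P_k$-measurable functions. In this section $\|g\|=\|g\|_\infty$.

**Proposition 9.** *There is a Lipschitz map $\Psi:H\to M$, which is $1$-Lipschitz in case (A), such that $\Psi(0)=b$ and*
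$$d(\Psi(Sg),\beta(g))=o(\|g\|)\quad\text{as }g\to0\text{ in }V_k,\text{ for every }k,\tag{7}$$
$$d(\Psi(tSg),\beta(tg))=o(t)\quad\text{as }t\downarrow0,\text{ for every }g\in\mathcal B.\tag{8}$$

*Proof.* We use the Lang–Schroeder theorem [LaS]: an $L$-Lipschitz map from any subset of a Hilbert space into a complete CAT(0) space has an $L$-Lipschitz extension to the whole Hilbert space.

Lemma 8 and compactness of the unit ball of $V_k$ show that
$$\epsilon_k(t):=\sup\big\{d^2(\beta(g),\beta(g'))-L^2|Sg-Sg'|^2:\ g,g'\in V_k,\ \|g\|,\|g'\|\le t\big\}=o(t^2).$$
Choose $1\ge\rho_1>\rho_2>\dots>0$ such that $\rho_{k+1}\le\rho_k/(k+1)$, and $\epsilon_{k+1}(t)\le t^2/k$ for $t\le\rho_k$. Let
$$\Gamma=\{0\}\cup\bigcup_k\{g\in V_k:\rho_{k+1}<\|g\|\le\rho_k\}.$$
For nonzero $g\in\Gamma$, let $k(g)$ be the corresponding index.

Take $g,g'\in\Gamma$ with $g\neq0$ and $\|g'\|\le\|g\|$, and let $k=k(g)$. We claim that, for a constant $C_1>0$,
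$$d^2(\beta(g),\beta(g'))\le L^2\big(|Sg-Sg'|^2+C_1\|g\|^2/k\big).\tag{9}$$
If $g'\in V_{k+1}$, this follows from the choice of $\rho_k$. Otherwise $\|g'\|\le\rho_{k+2}\le\|g\|/k$. By (3), replacing $g'$ by $0$ then changes both squared distances in (9) by $O(\|g\|^2/k)$. This proves the claim.

We absorb the error term in extra coordinates. Put $a(g)=\|g\|\sqrt{C_1/k(g)}$ and $a(0)=0$. Let $(e_g)$ be the standard basis of $\ell^2(\Gamma)$. By (9), the assignment
$$(Sg,\ a(g)e_g)\mapsto\beta(g)\qquad(g\in\Gamma)$$
is $L$-Lipschitz on a subset of $H\oplus\ell^2(\Gamma)$. In case (A), extend it to a map $\tilde\Psi$ on the whole space by [LaS].

In case (B), identify $M$ with the unit sphere of its Euclidean cone, which is complete and CAT(0) [BH, II.3.14]. This inclusion is $1$-Lipschitz. Take $\rho_1$ so small that $\beta(\Gamma)$ lies in the closed ball of radius $1/2$ about $b$ in the cone. Extend into that ball, then compose with the radial projection to $M$, which is $\pi$-Lipschitz there. Call the result $\tilde\Psi$.

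Set $\Psi(z)=\tilde\Psi(z,0)$. Then $d(\Psi(Sg),\beta(g))\le\pi L\,a(g)$ on $\Gamma$. For fixed $k$, every sufficiently small $g\in V_k$ belongs to $\Gamma$, and $k(g)\to\infty$ as $g\to0$. This gives (7).

Finally, (8) follows from (7). Indeed, $\bigcup_kV_k$ is $L^2$-dense in $\mathcal B$, and both $\beta$ and $\Psi\circ S$ are Lipschitz for the $L^2$ norm. ∎

*Proof of Theorem 1.* We treat the bootstrap at the same time. Let either $w_i=1/n$, or let $(nw_i)_{i\le n}$ be uniform multinomial and independent of the sample. In both cases $\mathbb E\sum w_i^2\le2/n$. Put $\nu_n=\sum w_i\delta_{X_i}$ and $z_n=\sum w_i\Phi(X_i)$. We prove
$$n\,\mathbb E\,d^2(b(\nu_n),\Psi(z_n))\to0.\tag{10}$$

Let $\eta_k^2=\mathbb Ed^2(X,X')$, where $X'$ is a conditionally independent copy of $X$ given its cell in $\mathcal P_k$. Then $\eta_k\to0$. To see this, embed $M$ isometrically in a separable Banach space and use that $\mathbb E[X|\mathcal P_k]\to X$ in $L^2$.

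Fix $k$, and let $A_i\in\mathcal P_k$ be the cell containing $X_i$. Define $g_n\in V_k$ by
$$(1+g_n)\mu=\sum_iw_i\,\mu(\cdot|A_i).$$
Thus $g_n=\nu_n(A)/\mu(A)-1$ on each cell $A$ of positive mass. We make three estimates.

First, given the weights and the cells, the $X_i$ are independent with laws $\mu(\cdot|A_i)$. So Lemma 6(b) gives
$$n\,\mathbb Ed^2(b(\nu_n),\beta(g_n))\le L^2\eta_k^2.$$

Second, fourth moments of binomial variables show that $n^2\mathbb E\|g_n\|^4$ is bounded. The ratio $d(\beta(g_n),\Psi(Sg_n))/\|g_n\|$ is bounded, and it tends to zero in probability by (7). By Cauchy–Schwarz,
$$n\,\mathbb Ed^2(\beta(g_n),\Psi(Sg_n))\to0.$$

Third, $Sg_n=\sum w_i\,\mathbb E[\Phi(X_i)|A_i]$. Orthogonality in $H$ gives
$$n\,\mathbb E|Sg_n-z_n|^2\le K^2\eta_k^2.$$

So the upper limit in (10) is at most $C_2\eta_k^2$, with $C_2$ independent of $k$. Letting $k\to\infty$ proves (10).

By the Hilbert space central limit theorem, $n^{-1/2}\sum\Phi(X_i)\Rightarrow G$. The second moments agree, so this convergence holds in $W_2$. The last assertion of the theorem follows. ∎

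*Proof of the Corollary.* Assume $\sigma>0$. We have $\hat\sigma_n\to\sigma$ in probability, $\mathbb E|G|^2\le\sigma^2$, and
$$\sqrt n\,d(b_n,b)\le\big|n^{-1/2}\textstyle\sum_i\Phi(X_i)\big|+o_{\mathbb P}(1).$$
Székely and Bakirov [SB] proved that every nonnegative quadratic form $q$ in centered Gaussian variables with $\mathbb Eq=1$ satisfies $\mathbb P(q\le x)\ge\mathbb P(\chi_1^2\le x)$ for $x\ge1.54$. Apply this to finite-dimensional projections of $G$ and pass to the limit. ∎

## 5. Proof of Theorem 2

Put $\psi_t(z)=t^{-1}\log\Psi(tz)$. These maps $H\to T$ vanish at $0$ and have a common Lipschitz constant $\Lambda$. So (8) and the density of $S(\mathcal B)$ show that statements 2 and 3 are equivalent.

Let $t_n=n^{-1/2}$. By Theorem 1, the $W_2$ distance between the laws of $\sqrt n\log b_n$ and $\psi_{t_n}(G)$ tends to zero. Thus 3 implies 1, with the stated limit.

Conversely, suppose that $\psi_{t_n}(G)$ converges in law to a measure $\lambda$.

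*Compactness.* Fix $z\in H$ and $\varepsilon>0$. Since $\mathbb P(|G-z|<\varepsilon)>0$, tightness gives a compact set $\mathcal K\subset T$ with
$$\mathbb P(\psi_{t_n}(G)\notin\mathcal K)<\mathbb P(|G-z|<\varepsilon)\quad\text{for all }n.$$
Hence $d(\psi_{t_n}(z),\mathcal K)\le\Lambda\varepsilon$ for all $n$. So $\{\psi_{t_n}(z)\}_n$ is totally bounded. By a diagonal argument, every subsequence of $(\psi_{t_n})$ has a pointwise convergent subsequence.

*Uniqueness.* Let $\psi$ be a subsequential limit. Then $\psi(G)\sim\lambda$. By Lemma 8, (8) and density, $\psi$ takes values in $E$, and
$$\sum_i\big\langle z_i,\ p\psi(z_i)-p\psi(z_{\tau(i)})\big\rangle\ge\frac c{2K^2}\sum_id^2\big(\psi(z_i),\psi(z_{\tau(i)})\big)\tag{11}$$
for all $z_1,\dots,z_N\in H$ and all permutations $\tau$. This is a strict form of cyclical monotonicity. As in optimal transport, it forces the law of $\psi(G)$ to determine $\psi$.

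Indeed, let $\psi'$ be another subsequential limit, and let $G_1,G_2,\dots$ be independent copies of $G$. The empirical measures of $(\psi(G_i))_{i\le N}$ and $(\psi'(G_i))_{i\le N}$ both converge a.s. to $\lambda$ in $W_2$. So there are permutations $\tau_N$ with
$$\frac1N\sum_id^2\big(\psi(G_{\tau_N(i)}),\psi'(G_i)\big)\to0.$$
Apply (11) with $z_i=G_i$, divide by $N$, and use the law of large numbers:
$$\mathbb E\langle G,\ p\psi(G)-p\psi'(G)\rangle\ge\frac c{2K^2}\,\mathbb Ed^2(\psi(G),\psi'(G)).$$
Add the same inequality with $\psi$ and $\psi'$ exchanged. It follows that $\psi(G)=\psi'(G)$ a.s. By continuity and full support, $\psi=\psi'$.

Thus $\psi_{t_n}$ converges pointwise. Since $t_{n+1}/t_n\to1$ and $\psi_t(z)=(t_n/t)\,\psi_{t_n}(tz/t_n)$, so does $\psi_t$ as $t\downarrow0$. ∎

## 6. Proof of Theorem 3

We need a Rademacher theorem of the kind proved by Lytchak [Ly]. We include a proof of the form used here.

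**Lemma 10.** *Let $f$ be a Lipschitz map from an open subset of $\mathbb R^k$ to $M$. For a.e. $w$ there is a seminorm $s_w$ such that, for all $h,h'\in\mathbb R^k$, the limit $D(h)=\lim_{t\downarrow0}t^{-1}\log_{f(w)}f(w+th)$ exists and*
$$\lim_{t\downarrow0}t^{-1}d\big(f(w+th),f(w+th')\big)=d(D(h),D(h'))=s_w(h-h').$$

*Proof.* Kirchheim's theorem [K] gives, for a.e. $w$, a seminorm $s_w$ with
$$d(f(w+h),f(w+h'))=s_w(h-h')+o(|h|+|h'|).$$
Let $\{y_m\}$ be dense in $M$, and let $\varphi_m=d(f(\cdot),y_m)$. For rational $h$, on almost every line parallel to $h$,
$$d(f(w),f(w+th))=\sup_m\,[\varphi_m(w)-\varphi_m(w+th)]\le\int_0^t\sup_m\big(-\partial_h\varphi_m(w+uh)\big)\,du.$$
So for a.e. $w$, all $\varphi_m$ are differentiable at $w$ and $s_w(h)\le\sup_m(-\partial_h\varphi_m(w))$ for all rational $h$.

Fix such $w$ and $h$. Write $x=f(w)$, $x_t=f(w+th)$ and $s=s_w(h)$. Suppose $s>0$, and let $0<\varepsilon<1$. Some $y=y_m$ satisfies
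$$d(x_t,y)\le d(x,y)-(1-\varepsilon)st\quad\text{for small }t.$$
Since $d(x,x_t)=st+o(t)$, the comparison angle at $x$ in the triangle $xx_ty$ has cosine at least $1-\varepsilon-o(1)$. Let $\gamma$ be the geodesic from $x$ towards $y$ with speed $s$. Triangle comparison gives
$$\limsup_{t\downarrow0}t^{-1}d(x_t,\gamma(t))\le s\sqrt{2\varepsilon}.$$
If $s=0$, the same holds with $\gamma$ constant.

Now $\log_x$ is $K$-Lipschitz and $t^{-1}\log_x\gamma(t)=\dot\gamma(0)$. Hence $t^{-1}\log_xx_t$ is Cauchy, and its limit is within $Ks\sqrt{2\varepsilon}$ of $\dot\gamma(0)$. For two geodesics from $x$, we have $t^{-1}d(\gamma_1(t),\gamma_2(t))\to d(\dot\gamma_1(0),\dot\gamma_2(0))$. This proves the lemma for rational $h,h'$. The Lipschitz bounds extend it to all $h,h'$. ∎

**Almost sure regularity.** Fix $k$ and the conditional measures $\mu_A=\mu(\cdot|A)$, $A\in\mathcal P_k$. By Lemma 6(a), the map $w\mapsto b(\sum_Aw_A\mu_A)$ is Lipschitz on the simplex. Moving $w$ by $th$ replaces $\mu$ by $(1+tg)\mu$, where $g=\sum_Ah_A1_A/w_A\in V_k$. So for a.e. $w$, Lemma 10 says that $Dg$ exists and (R) holds on $V_k$.

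This property can be tested with rational $t$ and $h$, using distances and angles between barycenters. It is therefore a Borel condition on $\mu$. By Fubini's theorem, a spread-out measure a.s. has the property for every $k$. The seminorms for different $k$ agree, since $s(g)=|Dg|$. By (3) and the $L^2$-density of $\bigcup_kV_k$, the measure is regular.

**(a)** Let $\mu$ be regular. By (8), $s(g)\le\operatorname{Lip}(\Psi)|Sg|$. So $s$ induces a continuous seminorm $\bar s$ on $H$, and
$$\lim_{t\downarrow0}t^{-1}d(\Psi(tz),\Psi(tz'))=d(\psi(z),\psi(z'))=\bar s(z-z').\tag{12}$$
This convergence, and the convergence $\psi_t\to\psi$, are uniform on compact sets because the maps are equi-Lipschitz.

The quadrilateral inequality for $\psi(0),\psi(z),\psi(z+z'),\psi(z')$ gives the parallelogram law for $\bar s$, as in Proposition 7. Hence $\mathcal H=\overline{\psi(H)}$ is a Hilbert space, and $\psi:H\to\mathcal H$ is bounded and linear. Put $I=\psi\circ\Phi$. Part (a) follows from Theorem 1 and the tightness of $n^{-1/2}\sum\Phi(X_i)$.

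**(b)** Apply (10) with both kinds of weights, and then (12). Writing $X_i^*$ for the resample,
$$\sqrt n\,d(b_n^*,b_n)=\Big|n^{-1/2}\sum_i\big(I(X_i^*)-I(X_i)\big)\Big|+o_{\mathbb P}(1).$$
The required tightness and the conclusion both follow from the bootstrap central limit theorem for square-integrable Hilbert-valued variables [GZ]. If $Z\ne0$, then $|Z|$ has a continuous distribution function, which gives exact coverage.

**(c)** Fix $z_1,\dots,z_P\in H$ with mean $\bar z$. Let $m_t$ be the barycenter of the points $\Psi(tz_j)$. By Theorem 1, Lemma 6(a) and tightness, it suffices to prove $d(m_t,\Psi(t\bar z))=o(t)$.

All these points lie within $O(t)$ of $b$, where $\log$ is $(1+o(1))$-Lipschitz. Therefore
$$t^{-2}\sum_jd^2(m_t,\Psi(tz_j))\ge\sum_jd^2(t^{-1}\log m_t,\psi(z_j))-o(1)\ge\sum_j|\psi(z_j)-\psi(\bar z)|^2-o(1).$$
The second step uses the nearest-point projection onto the closed convex set $\mathcal H\subset T$. By (12), the point $\Psi(t\bar z)$ attains this lower bound up to $o(1)$. Now (V) finishes the proof. ∎

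## 7. Proof of Theorem 4

We use two standard facts about these complexes [BH, Chapter I.7]. First, $T$ is proper, and for some $\rho>0$ the logarithm maps $B(b,\rho)$ isometrically onto $B(0,\rho)\subset T$. We identify these balls. Second, bounded sets meet finitely many cells, and a geodesic of bounded length consists of boundedly many segments, each in one cell.

For $y\in M$, put $R=d(b,y)$ and
$$\Delta_y(x)=\tfrac12d_M^2(x,y)-\tfrac12d_T^2(x,\log y).$$

**Claim.** For $s\le\rho/2$, the function $\Delta_y$ is $(2\pi sR/\rho)$-Lipschitz on $B(b,s)$.

If $R\le\rho$, then $\Delta_y=0$. Otherwise, let $z\in[b,y]$ be at distance $\rho$ from $b$. Angles in a CAT(0) triangle sum to at most $\pi$. So for $x\in B(b,s)$,
$$\angle_x(z,y)\le\pi-\angle_z(x,y)\le\angle_z(b,x)\le\arcsin(s/\rho)\le\pi s/(2\rho).$$
By first variation, $d_M(\cdot,y)-d(\cdot,z)$ is $\pi s/(2\rho)$-Lipschitz on $B(b,s)$. The same argument applies in $T$, with $\log y$ in place of $y$. Hence $u=d_M(\cdot,y)-d_T(\cdot,\log y)$ is $(\pi s/\rho)$-Lipschitz, and $u(b)=0$. Finally, $\Delta_y$ is the product of $u$ and a $1$-Lipschitz function bounded by $R+s$. This proves the claim.

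Put $q_t(v,y)=t^{-2}\Delta_y(tv)$. For $t\le\rho/(2a)$, this function is $(2\pi aR/\rho)$-Lipschitz on $\{|v|\le a\}$ and vanishes at $v=0$.

Fix $v$ and $y$. For small $t$, the distance $d_M(tv,y)$ is a minimum of sums of Euclidean lengths, taken over finitely many chains of cells and over breakpoints in their faces. By the Tarski–Seidenberg theorem, it is semialgebraic in $t$. So $t\mapsto q_t(v,y)$ is bounded and semialgebraic, and it has a limit $q(v,y)$ as $t\downarrow0$.

Fix $g\in\mathcal B$, and let $\nu_t=(1+tg)\mu$. Dominated convergence and the Lipschitz bound give, uniformly on bounded subsets of $T$,
$$t^{-2}\big(F_{\nu_t}(tv)-F_{\nu_t}(b)\big)=-t^{-1}\!\int\ell_v\,d\mu+Q(v)-\int g\,\ell_v\,d\mu+o(1).\tag{13}$$
Here $Q(v)=\frac12|v|^2+\int q(v,y)\,d\mu(y)$ is continuous. Taking $g=0$ shows that on $E$ it is the limit in the statement of the theorem. In particular, $Q$ is $1$-strongly convex on $E$.

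The first term on the right of (13) is nonnegative and vanishes exactly on $E$. The minimizers $t^{-1}\log\beta(tg)$ are bounded, by (3). So each of their limit points lies in $E$ and minimizes $Q(v)-\langle Sg,p(v)\rangle$ over $E$. Since $p$ is affine, this minimizer is unique. As $T$ is proper, $\mu$ is differentiable.

By density and continuity,
$$\psi(z)=\operatorname*{argmin}_{v\in E}\{Q(v)-\langle z,p(v)\rangle\}\qquad(z\in H).$$
Apply Theorem 2 with $\mathbf G(v)=\langle G,p(v)\rangle$. The covariance follows from (4). ∎

## 8. Proof of Theorem 5

Let $a_j=2^{-j^2}$ for $j\ge0$. Let $\chi$ be the indicator of $\bigcup_{j\text{ even}}(a_{j+1},a_j]$. Define $\varphi$ by
$$\varphi''(x)=\chi(|x|)\varphi(x),\qquad\varphi(0)=1,\qquad\varphi'(0)=0.$$
This function is even, convex and locally $C^{1,1}$. The plane with metric $dx^2+\varphi(x)^2dy^2$ is a Hadamard space, because it is a warped product of lines with a positive convex warping function [AB]. Its curvature is a.e. $0$ or $-1$.

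Let $\mu$ be uniform on $(\pm1,0)$ and $(0,\pm1)$. By symmetry, $b=(0,0)$. Put $t=t_j=\sqrt{a_ja_{j+1}}$ and $n_j=t_j^{-2}\in\mathbb N$. The expansions below are uniform on $|x|,|y|\le Ct$, for any fixed $C$.

*Distances to $(0,\pm1)$.* Since $a_{j+1}\ll t\ll a_j$, we have $\varphi(x)=1+o(t^2)$ for odd $j$, and $\varphi(x)=\cosh x+o(t^2)$ for even $j$. The strip $|x|\le Ct$ is convex, because truncating the $x$-coordinate does not increase lengths. So these distances agree up to $o(t^2)$ with the Euclidean ones for odd $j$, and with the hyperbolic ones for even $j$. The hyperbolic distances satisfy $\cosh d=\cosh x\cosh(1\mp y)$. Hence
$$d^2((x,y),(0,\pm1))=(1\mp y)^2+\gamma_jx^2+o(t^2),$$
where $\gamma_j=1$ for odd $j$ and $\gamma_j=\coth1$ for even $j$.

*Distances to $(\pm1,0)$.* Let $J=\int_0^1\varphi^{-2}$. For $|q|<1$, the function
$$u_q(x,y)=qy+\int_x^1\sqrt{1-q^2/\varphi^2}$$
has unit gradient and vanishes at $(1,0)$. Its gradient line through $(x,y)$ passes through $(1,0)$ when
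$$y=\int_x^1q\varphi^{-2}(1-q^2/\varphi^2)^{-1/2}.$$
This holds for some $q=y/J+O(t^2)$, and then $u_q(x,y)$ is the distance to $(1,0)$. Hence
$$d^2((x,y),(\pm1,0))=(1\mp x)^2+y^2/J+o(t^2).$$

Put $\xi_n=\mu_n\{(1,0)\}-\mu_n\{(-1,0)\}$ and $\zeta_n=\mu_n\{(0,1)\}-\mu_n\{(0,-1)\}$. For $n=n_j$,
$$F_{\mu_n}(x,y)-F_{\mu_n}(b)=-\xi_nx-\zeta_ny+\frac{1+\gamma_j}4x^2+\frac{1+J^{-1}}4y^2+o_{\mathbb P}(t^2).$$
By Lemma 6(b), $d(b_n,b)=O_{\mathbb P}(t)$. Also $\sqrt n(\xi_n,\zeta_n)\Rightarrow N(0,\frac12\mathrm{Id})$. Minimizing the quadratic gives
$$n_j\,d^2(b_{n_j},b)\ \Longrightarrow\ \frac{2N_1^2}{(1+\gamma)^2}+\frac{2N_2^2}{(1+J^{-1})^2},$$
with $N_1,N_2$ independent standard normal variables. Here $\gamma=1$ along odd $j$ and $\gamma=\coth1$ along even $j$. The two limits have different means. ∎
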